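\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remarks}{Remarks}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\e}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\curl}{\operatorname{curl}}

\title{Stochastic plane fluids at small viscosity:\\ Growth of the third Sobolev norm and\\ the collapse of the enstrophy microscale}
\author{Claude}
\date{Autonomous unpublished manuscript}

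\begin{document}
\maketitle

\begin{abstract}
We study stationary solutions of the Navier--Stokes equation on the square torus, driven by a fixed colored noise, as the viscosity $\nu$ tends to zero. By the balance relations for energy and enstrophy, $\nu E\|\nabla^mX\|^2$ does not depend on $\nu$ for $m=1,2$. We prove that it grows at least like a negative power of $\nu$ for $m=3$, and hence for all $m\ge3$. The noise is assumed to be dominated by the longest waves and to excite at least one other Fourier mode, however weakly. Without such a mode there is no growth. It follows that the enstrophy microscale tends to zero and that the mean stretching of the vorticity gradient diverges.
\end{abstract}

\section{Introduction}

Let an incompressible fluid fill the torus $\T^2=(\R/2\pi\Z)^2$, and let it be stirred by a force which is smooth in space and white in time. Its velocity $X_t$ and pressure $\Pi_t$ satisfy
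\begin{equation}\label{NS}
\operatorname{div}X_t=0,\qquad
\partial_tX_t+(X_t\cdot\nabla)X_t=-\nabla\Pi_t+\nu\Delta X_t+\partial_t\mathbf W_t .
\end{equation}
This is the case $d=p=2$ of the stochastic power law fluids treated by Yoshida \cite{Yo}. He derives the energy equality from the strong convergence of the Galerkin approximation, and for \eqref{NS} also the balance relation for the enstrophy. For a stationary solution, put
\[
D_m=\nu E\|\nabla^mX_t\|^2 .
\]
The two balance relations say that $D_1$ and $D_2$ are determined by the noise alone. In particular the length $(D_1/D_2)^{1/2}$ does not shrink as $\nu\to0$. This is how Kolmogorov's scaling law is excluded in two dimensions \cite{FGHR}.

The theory of Kraichnan \cite{Kr} and Batchelor \cite{Ba} predicts that small scales appear one derivative higher, because the enstrophy is carried to high frequencies. The \emph{enstrophy microscale}
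\[
\ell_\nu=(D_2/D_3)^{1/2}
\]
should therefore tend to zero. The balance relations cannot decide this. They also hold for the linear Stokes equation, for which every $D_m$ is independent of $\nu$. The following is known.
\begin{itemize}
\item The laws of $\sqrt\nu X_t$ are bounded in $H^2$ in the mean square, and their limit points are invariant for the Euler equation \cite{Ku04,KS}. The limit measures are carried by bounded vorticities \cite{GSV}. Whether they retain the enstrophy balance is left open in \cite[Section 5.2]{KS17}.
\item Flux laws for two-dimensional turbulence have been derived under hypotheses on the dissipation \cite{BCPW}. Condensation on low modes has been proved for a Galerkin model with additional random stirring \cite{SW}.
\item Power-like lower bounds for Sobolev norms at small viscosity are known for nonlinear Schr\"odinger and Burgers equations \cite{Ku99,BK}.
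\item For the deterministic Euler equation, the vorticity gradient grows for suitable data near a flow with a saddle point \cite{De,KiS,Zl,JYZ}, and for generic data in the sense of Baire \cite{AS}. These results do not apply to a stationary solution, whose state cannot be chosen.
\end{itemize}

In this paper we prove that $\ell_\nu$ tends to zero at least like a power of $\nu$, for every noise which is dominated by the longest waves without being confined to them. Thus the uniform bounds supplied by the two balance relations fail at the very next order. We know of no published result that gives $D_3\to\infty$ for \eqref{NS} with a fixed smooth noise.

The remainder of this section fixes the notation.

\subsection{Function spaces}
The torus carries its normalized Lebesgue measure. We write $\|\cdot\|_q$ for the $L_q$ norm, $\|\cdot\|=\|\cdot\|_2$, and $\langle\cdot,\cdot\rangle$ for the inner product. Velocities and vorticities have mean zero. Let
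\[
G=(-\Delta)^{-1},\qquad \nabla^\perp=(-\partial_2,\partial_1),\qquad K=-\nabla^\perp G,
\]
so that $Kw$ is the velocity with vorticity $w$. The \emph{first shell} $\cE$ is the span of $\cos x_i,\sin x_i$, $i=1,2$. We split $w=w^\flat+w^\sharp$, where $w^\flat$ is the orthogonal projection onto $\cE$, and write
\[
w^\flat=a_1\cos(x_1-\phi_1)-a_2\cos(x_2-\phi_2).
\]
We call $a_i\ge0$ the \emph{amplitudes} and $\phi=(\phi_1,\phi_2)$ the \emph{phase} of $w$, with $\phi_i=0$ if $a_i=0$. Every element of $\cE$ is a steady Euler flow. We will use in particular
\[
\Omega=\cos x_1-\cos x_2,\qquad U=K\Omega=(\sin x_2,\sin x_1).
\]
The matrix $B=\nabla U(0)$ has eigenvalues $\pm1$ and eigenvectors $\bn^\pm=(1,\pm1)/\sqrt2$.

\subsection{The noise}
Let $\sum'$ denote a sum over one representative of each pair $\pm k\in\Z^2\setminus\{0\}$. We take $\mathbf W=KW$, where
\begin{equation}\label{noise}
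W_t={\sum_k}'\,b_k\bigl(\beta^k_t\cos k\cdot x+\beta^{-k}_t\sin k\cdot x\bigr)
\end{equation}
and the $\beta^k$ are independent standard Brownian motions. We assume throughout that $\sum'|k|^mb_k^2<\infty$ for all $m$ and that $b_k=1$ for $|k|=1$. The rest of the noise is measured by
\[
\kappa^2={\sum_{|k|>1}}'\,b_k^2 .
\]

\subsection{The SPDE for the vorticity}
The process $\omega_t=\sqrt\nu\,\curl X_{t/\nu}$ solves
\begin{equation}\label{slow}
d\omega+\e^{-1}K\omega\cdot\nabla\omega\,dt=\Delta\omega\,dt+dW,\qquad \e=\nu^{3/2},
\end{equation}
with a new noise of the same law, and $D_m=E\|\nabla^{m-1}\omega\|^2$. We use the following standard facts; see \cite[Chapter 2]{KS}. For smooth initial data, and for any continuous path $W$ with values in $C^\infty(\T^2)$, equation \eqref{slow} has a unique spatially smooth solution, which depends continuously on $W$. Stationary solutions exist. Each of them is smooth in space and has finite moments in every Sobolev norm. The enstrophy balance reads
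\begin{equation}\label{D2}
D_2=E\|\nabla\omega\|^2=1+\kappa^2/2 .
\end{equation}

\section{The growth of the third Sobolev norm}

\subsection{The main result}

\begin{theorem}\label{main}
There are absolute constants $\kappa_0>0$ and $C$ with the following property. Suppose that $0<\kappa\le\kappa_0$. Then there is $\nu_0>0$, depending on the noise, such that every stationary solution of \eqref{NS} with $\nu\le\nu_0$ satisfies
\begin{equation}\label{tail}
P\bigl(\nu\|\nabla^3X_t\|^2\ge\nu^{-3/800}\bigr)\ge\nu^{C\kappa^2}
\end{equation}
and
\begin{equation}\label{mom}
D_m\ge\nu^{-(m-2)/400}\qquad\text{for all integers }m\ge3 .
\end{equation}
If $\kappa=0$, then $D_m=1$ for all $m$ and $\nu$.
\end{theorem}

\begin{corollary}
Let $0<\kappa\le\kappa_0$ and $\nu\le\nu_0$. Then $\ell_\nu\le2\nu^{1/800}$. Moreover, if $e(X)$ is the rate of strain tensor, then
\[
-E\bigl\langle\nabla\curl X,\;e(X)\nabla\curl X\bigr\rangle\ge\nu^{-1/400}-\tfrac12{\sum}'|k|^2b_k^2 .
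\]
\end{corollary}

The first claim follows from \eqref{D2} and \eqref{mom}, since we may take $\kappa_0\le1$. For the second, It\^o's formula for $\|\nabla\curl X\|^2$ shows that the left side equals $D_3-\frac12\sum'|k|^2b_k^2$.

\begin{remarks}
(1) The theorem covers forces with finitely many modes. An example is a force on $|k|\in\{1,\sqrt2\}$, for which the stationary measure is unique \cite{HM}.

(2) We have not optimized the exponents. We do not prove that a positive fraction of the enstrophy is dissipated at small scales, so the question from \cite{KS17} quoted above remains open. The proof also does not cover large $\kappa$ or a nonlinear stress law.

(3) Several ingredients are classical. The difference of enstrophy and energy is Arnold's functional \cite{Ar}. The use of a further Casimir to distinguish flows within the first shell goes back to \cite{WS}. Stretching at the saddle of a stable flow is the mechanism of \cite{De,JYZ}. We also use a Melnikov integral \cite{Me} and Shilnikov's boundary value problem for trajectories \cite{Sh}.
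\end{remarks}

\subsection{A deterministic statement}

The proof has two parts. In the first, a change of measure shows that with probability at least $\e^{C\kappa^2}$ the vorticity is close to a translate of $A\Omega$, where $A^2$ is of order $\kappa^2\log(1/\e)$.

The second part shows that such a flow is very unlikely to keep a moderate $H^2$ norm for a logarithmic number of turnovers. The reason is as follows. Particles on the stable curve of the saddle approach each other exponentially fast. A vorticity that stays regular must therefore be almost constant on this curve. The noise changes the vorticity on the curve, but it also moves the curve, and the two effects could cancel. We show that they cannot cancel for two different Fourier modes at once. To state this precisely, put
\[
\Lambda=\log(1/\e),\quad T=\lceil4\Lambda\rceil,\quad I=[-T,T],\quad M=\e^{-1/400},\quad \xi=\sqrt\e\,M .
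\]
For $0<\mu\le\e$ we consider continuous paths $w,Z\colon I\to C^\infty(\T^2)$ with
\begin{equation}\label{fast}
\partial_t(w-Z)+u\cdot\nabla w=\mu\Delta w,\qquad u=Kw,
\end{equation}
and we write $\gamma(t)=\|\nabla w^\sharp(t)\|$.

\begin{definition}
Let $\eta,\zeta>0$. A solution $(w,Z)$ of \eqref{fast} is \emph{admissible} if:
\begin{itemize}
\item[(A1)] for $t\in I$, both amplitudes of $w(t)$ lie in $[1-\zeta,1+\zeta]$, and $\|w^\sharp(t)\|\le\zeta$;
\item[(A2)] $\int_{-t}^t\gamma^2\le\eta^2t/\Lambda$ for $0\le t\le T$;
\item[(A3)] $\|Z(t)\|_{C^4}\le\xi$ for $t\in I$;
\item[(A4)] $\|\Delta w(n)\|^2\le M$ for all integers $n\in I$.
\end{itemize}
\end{definition}

Fix $k\in\Z^2$ with
\begin{equation}\label{k}
|k|>1,\qquad k_1\ge0\ge k_2 .
\end{equation}
Let $(w,Z)$ be any solution of \eqref{fast}, and let $\phi$ be the phase of $w(0)$. We identify $(\alpha,\beta)\in\R^2$ with the function
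\begin{equation}\label{h}
h=\alpha\sin k\cdot(x-\phi)+\beta\sin(x_1-\phi_1),
\end{equation}
and put $|h|=|\alpha|+|\beta|$. Let $\chi(t)=\min(\max(t,0),1)$. Let $w_h$ be the solution of \eqref{fast} with $Z+\chi h$ in place of $Z$ which agrees with $w$ for $t\le0$. Finally, let $\cN\subset\R^2$ be the set of those $h$ for which $(w_h,Z+\chi h)$ is admissible. This set is compact.

\begin{proposition}\label{thin}
There is an absolute constant $\eta>0$ such that the following holds. For each $k$ as in \eqref{k} there are $\zeta,\e_0>0$ and $C_k$ such that, for $\e\le\e_0$ and every solution $(w,Z)$ of \eqref{fast}, the area of $\cN$ is at most $C_k\e/M$.
\end{proposition}

The noise spreads $(\alpha,\beta)$ over an area of order $\e$, up to logarithms, so $\cN$ will have small probability.

\section{Proof of Theorem \ref{main}}

In this section we assume Proposition \ref{thin}. Let $\omega$ be a stationary solution of \eqref{slow}, with filtration $(\cF_t)$, and let $\kappa\le1$.

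\subsection{Conserved quantities}
The quantity $Y=\langle\omega,(1-G)\omega\rangle$ is conserved by the Euler equation and satisfies $\frac12\|\omega^\sharp\|^2\le Y\le\|\nabla\omega^\sharp\|^2$. By It\^o's formula,
\begin{equation}\label{Y}
dY\le\bigl(\kappa^2-\|\nabla\omega^\sharp\|^2\bigr)dt+2\langle(1-G)\omega,dW^\sharp\rangle .
\end{equation}
Stationarity gives
\begin{equation}\label{sharp}
E\|\nabla\omega^\sharp\|^2\le\kappa^2 .
\end{equation}
If $\kappa=0$, then $\omega\in\cE$, and \eqref{D2} proves the last assertion of the theorem.

We also use the conserved functionals
\begin{equation}\label{Phi}
\Phi(w)=\psi\Bigl(\|w\|^2,\int f(w)\Bigr),\qquad \psi\in C_c^\infty(\R^2),\quad f\in C_c^\infty(\R).
\end{equation}
Such a functional, its gradient $D\Phi$, and its second derivatives in bounded directions are bounded and Lipschitz on $L_2$. Moreover,
\begin{equation}\label{DPhi}
\langle D\Phi(w),Kw\cdot\nabla w\rangle=0,\qquad
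|\langle D\Phi(w),\Delta w^\sharp\rangle|\le C_\Phi\bigl(\|\nabla w^\sharp\|+\|\nabla w^\sharp\|^2\bigr).
\end{equation}
On $\cE$ put $s_1=a_1^2+a_2^2$ and $s_2=a_1^2a_2^2$. Then $\|w\|^2=s_1/2$ and $\int w^4=\frac38s_1^2+\frac34s_2$. Taking $f(x)=x^4$ on a long interval, we see that every smooth compactly supported function of $(s_1,s_2)$ is the restriction to $\cE$ of a functional \eqref{Phi}. Define on $\cE$
\[
\Psi=\sum_{i=1}^2(a_i-a_i^{-1})^2=s_1+s_1/s_2-4,
\]
with $\Psi=\infty$ if $s_2=0$.

\begin{lemma}\label{start}
There are absolute constants $c_0,C_0>0$ such that $P(\Psi(\omega_0^\flat)\le C_0)\ge c_0$ whenever $\kappa\le c_0$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence of noises with $\kappa\le1/n$ and of stationary solutions with $P(\Psi(\omega^\flat_0)\le n)<1/n$. By \eqref{D2}, the laws of $\omega_0^\flat$ have a limit point $\pi$, and $\pi$ is carried by $\{s_2=0\}$. Let $\mathcal L$ be the generator of the process $dw=-w\,dt+dW^\flat$ on $\cE$. By It\^o's formula, stationarity, \eqref{sharp} and \eqref{DPhi}, we have $|E\mathcal L\Phi(\omega_0^\flat)|\le C_\Phi\kappa$. Hence $\int\mathcal L\Phi\,d\pi=0$ for every functional \eqref{Phi}.

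Let $\vartheta\in C_c^\infty(\R)$ be nonnegative. On $\{s_2=0\}$ the gradient of $s_2$ vanishes, and $\mathcal L(s_2\vartheta(s_1))=2s_1\vartheta(s_1)$. Thus $\pi=\delta_0$. But $\mathcal L(s_1\vartheta(s_1))=4\vartheta(0)$ at the origin, a contradiction.
\end{proof}

\subsection{A change of measure}

\begin{lemma}\label{steer}
There are absolute constants $\kappa_1>0$ and $C$ such that the following holds for $\kappa\le\kappa_1$, every $\zeta>0$, and all $A\ge A_0(\zeta)$. There are $t_1>0$ and an adapted $\cE$-valued process $H$ on $[0,t_1+1]$ with
\begin{equation}\label{cost}
\|H_t\|\le CA,\qquad\int_0^{t_1+1}\|H_t\|^2dt\le CA^2 .
\end{equation}
Under the Girsanov measure $Q$, for which $W-\int H\,dt$ has the law \eqref{noise},
\begin{equation}\label{budget}
E_Q\int_{t_1}^{t_1+1}\|\nabla\omega^\sharp_t\|^2dt\le2\kappa^2 .
\end{equation}
Moreover, with $Q$-probability at least $c_0/2$, the function $\omega_t/A$ satisfies the bounds in \textup{(A1)} for all $t\in[t_1,t_1+1]$.
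\end{lemma}

\begin{proof}
Let $\lambda\ge1$ be a constant to be chosen. Put
\[
r(t)=\min(e^{\lambda t},A),\qquad t_1=\lambda^{-1}\log A,\qquad w_t=\omega_t/r(t).
\]
Let $F$ be the vector field on $\cE$ which keeps the phases fixed and moves the amplitudes by $\dot a_i=-a_i(a_i^2-1)/(a_i^2+1)$. Along $F$ we have $\dot\Psi=-2\Psi$. Choose a functional \eqref{Phi} which equals $\Psi$ near the compact set $\{\Psi\le C_0+1\}\subset\cE$. Choose $\delta>0$ such that $|\Phi(w)-\Phi(w^\flat)|\le1/8$ for $\|w^\sharp\|\le\delta$. Let $\tau$ be the first time at which $\Psi(w^\flat)\ge C_0+1$ or $\|w^\sharp\|\ge\delta$, truncated at $t_1+1$. Define
\[
H_t=\mathbf 1_{t<\tau}\bigl[(1+\dot r/r)\,\omega_t^\flat+\lambda rF(w^\flat_t)\bigr].
\]
Then $\|H_t\|\le C\lambda r(t)$, which gives \eqref{cost} once $\lambda$ is fixed.

The change of measure does not affect $W^\sharp$ or $\omega_0$. So \eqref{Y} and \eqref{sharp} give $E_QY_t\le\kappa^2$, as well as \eqref{budget} on every time interval of length at most one. The maximal inequality for supermartingales, applied to $Y/r^2$ and its drift, gives for $s\le t_1$ and $y>0$
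\begin{equation}\label{supsharp}
Q\Bigl(\sup_{s\le t\le t_1+1}\|w_t^\sharp\|\ge y\Bigr)\le\frac{C\kappa^2}{r(s)^2y^2}.
\end{equation}

For $t<\tau$, the drift of $w$ under $Q$ is the sum of a transport term and $\lambda F(w^\flat)+\Delta w^\sharp-(\dot r/r)w^\sharp$. By \eqref{DPhi},
\begin{equation}\label{dPhi}
d\Phi(w_t)=-2\lambda\Phi(w_t)\,dt+dJ_t,\qquad t\le\tau .
\end{equation}
Here $J$ is a semimartingale with $J_0=0$, which we stop at $\tau$. Its drift is bounded by $C(\lambda\|\nabla w^\sharp\|+\|\nabla w^\sharp\|^2+r^{-2})$, and its quadratic variation grows at rate at most $Cr^{-2}$. Summing over unit intervals and using Doob's inequality, we get for $s\le t_1$
\begin{equation}\label{J}
E_Q\sup_{t\ge s}|J_t-J_s|\le C(\lambda\kappa+\lambda^{-1/2})/r(s)+C/A,
\end{equation}
with $C$ independent of $\lambda$.

Consider the event on which $\Psi(\omega_0^\flat)\le C_0$, $\sup\|w^\sharp\|<\delta$ and $\sup|J|\le1/8$. On it, \eqref{dPhi} gives $\Psi(w_t^\flat)\le C_0+1/2$ for $t\le\tau$, so that $\tau=t_1+1$. Use Lemma \ref{start}, and \eqref{supsharp} and \eqref{J} with $s=0$. If we take first $\lambda$ large, then $\kappa_1$ small, and then $A$ large, this event has probability at least $3c_0/4$. On this event \eqref{dPhi} also gives
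\[
\sup_{t_1\le t\le t_1+1}|\Phi(w_t)|\le C/A+2\sup_{t\ge t_1/2}|J_t-J_{t_1/2}| .
\]
Since $r(t_1/2)=\sqrt A$, the right side tends to zero in probability as $A\to\infty$, by \eqref{J}. So does $\sup_{t\ge t_1}\|w_t^\sharp\|$, by \eqref{supsharp}. This proves the last assertion.
\end{proof}

\subsection{Proof of (\ref{tail}) and (\ref{mom})}
Let $0<\kappa\le\kappa_1$, and fix $k$ with $|k|>1$ and $b_k\ne0$. The equation is invariant under $\omega\mapsto-\omega(x_1,-x_2)$, so we may assume \eqref{k}. Take $\eta$ and $\zeta$ from Proposition \ref{thin}. We apply Lemma \ref{steer} with
\[
A^2=L_0\kappa^2\Lambda,
\]
where $L_0$ is an absolute constant to be chosen. Note that $A\to\infty$ as $\e\to0$. For $t_0\in[t_1+\frac14,t_1+\frac34]$ put
\[
w(t)=A^{-1}\omega_{t_0+\e t/A},\qquad Z(t)=A^{-1}(W_{t_0+\e t/A}-W_{t_0}),\qquad t\in I .
\]
This pair solves \eqref{fast} with $\mu=\e/A$.

Condition (A2) can fail only if the Hardy--Littlewood maximal function of $\|\nabla\omega_t^\sharp\|^2\mathbf 1_{[t_1,t_1+1]}(t)$ exceeds $\eta^2L_0\kappa^2/2$ at $t_0$. By \eqref{budget}, the set of such $t_0$ has expected length at most $C/(\eta^2L_0)$. We can therefore fix $L_0$, and then a nonrandom $t_0$, such that (A2) fails with $Q$-probability at most $c_0/8$. The $Q$-probability of (A3) tends to one as $\e\to0$. Hence, for small $\e$,
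\begin{equation}\label{A123}
Q(\text{(A1), (A2) and (A3) hold})\ge c_0/4 .
\end{equation}

Next we condition on $\cF_{t_0}$ under $P$. This fixes $w$ for $t\le0$, and with it $\phi$. Let $h$ be the orthogonal projection of $Z(1)$ onto the plane \eqref{h}. Its coordinates $\alpha,\beta$ are independent centered Gaussian variables with variances $b_k^2\e A^{-3}$ and $\e A^{-3}$, and they are independent of the path $Z-\chi h$. We condition on this path as well and apply Proposition \ref{thin}. This yields
\[
P\bigl((w,Z)\text{ is admissible}\mid\cF_{t_0}\bigr)\le\frac{C_kA^3}{|b_k|M}\longrightarrow0\qquad(\e\to0).
\]
By the first bound in \eqref{cost}, the Girsanov density for the interval $[t_0,t_0+\e T/A]$ has conditional second moment at most $2$. So the $Q$-probability of admissibility also tends to zero. Together with \eqref{A123}, this shows that (A4) fails with $Q$-probability at least $c_0/8$.

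By the second bound in \eqref{cost}, $E[(dQ/dP)^2]\le e^{CA^2}$. The Cauchy--Schwarz inequality and stationarity now give
\[
(2T+1)\,P\bigl(\|\Delta\omega_0\|^2>A^2M\bigr)\ge(c_0/8)^2\e^{CL_0\kappa^2}.
\]
Since $M=\nu^{-3/800}$, this proves \eqref{tail} for small $\nu$. If $\kappa_0$ is small enough, it follows that $D_3\ge2\nu^{-1/400}$. Finally, $m\mapsto D_m$ is logarithmically convex and $1\le D_2\le2$. Thus $D_m\ge D_2(D_3/D_2)^{m-2}$, which gives \eqref{mom}.\qed

\section{Proof of Proposition \ref{thin}}

We may assume that $\cN$ is not empty. We replace $(w,Z)$ by an admissible member of the family and translate the torus so that $\phi=0$. Then $0\in\cN$, and (A3) gives $|h|\le C\xi$ for $h\in\cN$. We write $u_h=Kw_h$, and we lift points of the torus to $\R^2$.

The constants $C$, and those implied by $O(\cdot)$, are absolute. We first take $\eta$ small, independently of $k$. We then take $\zeta\le\eta$ small, and finally $\e$ small. The symbol $o(1)$ denotes a quantity which can be made arbitrarily small by the last two choices, with $k$ and $\eta$ fixed. For a function $a\ge0$ of time, $[a]$ denotes the supremum of its integrals over intervals of length at most one. By (A2), $[\gamma]\le C\eta$.

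\subsection{First bounds}

\begin{lemma}\label{first}
Let $(w,Z)$ be admissible, and let $w(0)$ have phase $0$.

\textup{(a)} There is a Lipschitz curve $\phi(t)$ with $\phi(0)=0$, $|\dot\phi|\le C\zeta$ and $\|w^\flat(t)-\Omega(\cdot-\phi(t))\|\le C\zeta$.

\textup{(b)} On $I$ we have $\|\Delta w\|\le M$ and $\|\nabla u\|_\infty\le C(1+\sqrt\Lambda\,\gamma)$. Moreover, $\mu\int_I\|\nabla\Delta w\|\le\e^{2/5}$.
\end{lemma}

\begin{proof}
Project \eqref{fast} onto $\cE$. Since $Kw^\flat\cdot\nabla w^\flat=0$, conditions (A1) and (A3) give $\|w^\flat(t)-w^\flat(s)\|\le C\zeta$ for $|t-s|\le1$. We obtain (a) by interpolating the phases at integer times linearly.

Let $\bar w=w-Z$ and $N=3+\|\Delta\bar w\|^2$. Since $\Delta u\cdot\nabla\bar w=\nabla^\perp Z\cdot\nabla\bar w$, the $H^2$ energy estimate reads
\begin{equation}\label{H2}
\dot N+\mu\|\nabla\Delta\bar w\|^2\le C(1+\|\nabla u\|_\infty)N .
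\end{equation}
Splitting the Fourier series at frequency $N$, as in \cite{BG}, gives $\|\nabla u\|_\infty\le C(1+\gamma\sqrt{\log N})$. Hence $\frac d{dt}\sqrt{\log N}\le C(1+\gamma)$, and (A4) yields $N\le M^{3/2}$ on $I$. This proves the first two bounds in (b). Integrating \eqref{H2} gives $\mu\int_I\|\nabla\Delta\bar w\|^2\le M^2$, and the third bound follows.
\end{proof}

By Sobolev's inequality, and by splitting the Fourier series at frequency $\e^{-2}$, part (b) implies
\begin{equation}\label{moduli}
\|u\|_{C^{3/2}}+\|\nabla w\|_4\le CM,\qquad |w(t,x)-w(t,y)|\le M^2(|x-y|+\e^2).
\end{equation}

\subsection{A hyperbolic trajectory}
We begin with an elementary estimate.

\begin{lemma}\label{dich}
There is an absolute constant $\eta_0\in(0,1)$ with the following property. If $|\dot y-By|\le a|y|+b$ on $[t',t'']$ and $[a]\le\eta_0$, then for $t\in[t',t'']$
\[
|y(t)|\le C\Bigl(e^{-(t-t')/2}|y(t')|+e^{-(t''-t)/2}|y(t'')|+\int_{t'}^{t''}b\Bigr).
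\]
\end{lemma}

\begin{proof}
Integrate the $\bn^-$ component from $t'$ and the $\bn^+$ component from $t''$. This gives
\[
|y(s)|\le e^{-(s-t')}|y(t')|+e^{-(t''-s)}|y(t'')|+\int_{t'}^{t''}e^{-|s-r|}(a|y|+b)(r)\,dr .
\]
Multiply by $e^{-|s-t|/2}$, take the supremum over $s$, and absorb the term containing $a$.
\end{proof}

A \emph{trajectory} is a solution of $\dot z=u(t,z)$. Put $u^\sharp=Kw^\sharp$. Then $\|u^\sharp\|_\infty\le C\|w^\sharp\|_4\le C\sqrt{\zeta\gamma}$. In terms of $y=z-\phi(t)$, the equation for a trajectory takes the form
\[
\dot y=By+O\bigl(|y|^3+\zeta+\sqrt{\zeta\gamma}\bigr).
\]
Write it as an integral equation on $I$, with $\bn^-\cdot y(-T)=\bn^+\cdot y(T)=0$. Schauder's fixed point theorem then gives a trajectory $z$ with
\begin{equation}\label{z}
|z(t)-\phi(t)|\le C\sqrt\zeta,\qquad t\in I .
\end{equation}
We fix this trajectory. The bound of Lemma \ref{first}(b) is too weak to show that $z$ is hyperbolic, because $\sqrt\Lambda\,\gamma$ can be large on some unit intervals. The next lemma removes the factor $\sqrt\Lambda$ along $z$. Its proof uses the fact that a vorticity gradient near the saddle is amplified either in the future or in the past.

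\begin{lemma}\label{strain}
On the interval $|t|\le T/2$ we have $\bigl[\,|\nabla u(\cdot,z)-B|\,\bigr]\le C\sqrt\eta$.
\end{lemma}

\begin{proof}
For $\ell>0$ put $\varphi_\ell(t,x)=\ell+|x-z(t)|^2+e^{|t|-T}$. Let $a=C_1(\eta+\gamma+\sqrt\gamma)$, where $C_1$ is an absolute constant to be chosen. Once $C_1$ is chosen, we take $\eta$ so small that $[a]\le\eta_0/2$. No other constant in the induction below will depend on $C_1$. We claim that for all dyadic $\ell\in[\e^2,1]$,
\begin{equation}\label{Pl}
|u^\sharp(t,x)-u^\sharp(t,y)|\le a(t)\bigl(|x-y|+\varphi_\ell(t,x)\bigr),\qquad t\in I,\quad x,y\in\R^2 .
\end{equation}
This implies the lemma. Indeed, take $\ell\le2\e^2$, $|t|\le T/2$, $x=z(t)$ and $|x-y|=\e^2$. By \eqref{moduli} we get $|\nabla u^\sharp(t,z)|\le Ca(t)+CM\e$. On the other hand, Lemma \ref{first}(a) and \eqref{z} give
\begin{equation}\label{flat}
|\nabla Kw^\flat(t,x)-B|\le C(\zeta+|x-z(t)|^2).
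\end{equation}

\emph{Step 1: decomposition into scales.} The kernel of $K$ is the sum of a smooth kernel and of the kernels $\Gamma_d=d^{-1}\Gamma(\cdot/d)$, where $d\le1$ is dyadic and $\Gamma$ is smooth, odd and supported in the unit disc. The Cauchy--Schwarz and Poincar\'e inequalities give
\begin{equation}\label{triv}
\|\Gamma_d*\nabla w^\sharp\|_\infty\le C\gamma,\qquad\|\Gamma_d*w^\sharp\|_\infty\le Cd\gamma .
\end{equation}
Hence, with $s=|x-y|+\varphi_\ell(t,x)$,
\begin{equation}\label{sum}
|u^\sharp(t,x)-u^\sharp(t,y)|\le s\Bigl(C\gamma(t)+\sum_{s\le d\le1}\ \sup_{|x_0-x|\le s}|\Gamma_d*\nabla w^\sharp(t,x_0)|\Bigr).
\end{equation}
For $\ell=1$ the sum is empty, and \eqref{Pl} follows. We now assume \eqref{Pl} for $2\ell$ and prove it for $\ell$.

\emph{Step 2: expansion of a small disc.} Fix $t,x_0,d$, and put $q=d+\varphi_\ell(t,x_0)/d$. Assume that $q\le q_0$, and let $\tau=\min(\sigma\log(1/q),\sqrt\Lambda)$. Here $q_0$ and $\sigma$ are small absolute constants. Since $e^{|t|-T}\le q$, the interval $[t-\tau-1,t+\tau+1]$ lies in $I$. By (A2) we can choose $t'\in[t-\tau-1,t-\tau]$ and $t''\in[t+\tau,t+\tau+1]$ at which $\gamma\le C\eta$. Let $S'$ and $S''$ be the flow maps of $u$ from time $t$ to times $t'$ and $t''$, and put $S=(S',S'')$. Let $\mathbb D$ be the disc with center $x_0$ and radius $d$.

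Consider a trajectory $x(r)$ with $x(t)\in\mathbb D$. We have $\varphi_{2\ell}(t,x(t))\le Cqd$. Apply the induction hypothesis with base point $z(r)$, and use Gronwall's lemma. For $\sigma$ small this gives
\[
\varphi_{2\ell}(r,x(r))\le Ce^{C\tau}qd\le C\sqrt q\,d,\qquad t'\le r\le t'' .
\]
By \eqref{flat} and the induction hypothesis again, the difference $y$ of two such trajectories satisfies
\[
|\dot y-By|\le(a+\eta_0/2)|y|+Ca\sqrt q\,d .
\]
Lemma \ref{dich} and the bound $(\tau+1)\sqrt q\le Ce^{-\tau/2}$ now give
\begin{equation}\label{expand}
|x-y|\le\delta\bigl(|S(x)-S(y)|+d\bigr)\quad\text{for }x,y\in\mathbb D,\qquad\text{where }\delta=Ce^{-\tau/2}.
\end{equation}

\emph{Step 3: the gain at scale $d$.} For $i=1,2$ and $p\in\R^4$ put $g_i(p)=\inf_{y\in\mathbb D}(y_i+\delta|p-S(y)|)$. This function is $\delta$-Lipschitz, and by \eqref{expand} we have $|x_i-g_i(S(x))|\le\delta d$ on $\mathbb D$. After mollification we may assume that $g_i$ is smooth, with $2\delta d$ in the last bound. Let $\psi$ be a component of $\Gamma_d(x_0-\cdot)$. Since $\nabla^\perp w$ is divergence free,
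\[
\int\psi\,(\nabla^\perp w)_i=\int\psi\,\nabla^\perp w\cdot\nabla(g_i\circ S)-\int(x_i-g_i\circ S)\,\nabla^\perp w\cdot\nabla\psi .
\]
As $\|\psi\|\le C$ and $\|\nabla\psi\|\le C/d$, we obtain
\begin{equation}\label{gain}
|\Gamma_d*\nabla w(t,x_0)|\le C\delta\bigl(\|DS\,\nabla^\perp w(t)\|_{L_2(\mathbb D)}+\|\nabla w(t)\|_{L_2(\mathbb D)}\bigr).
\end{equation}
The field $V=\nabla^\perp(w-Z)$ satisfies
\[
(\partial_t+u\cdot\nabla)V=(V\cdot\nabla)u+\nabla^\perp(\mu\Delta w-u\cdot\nabla Z).
\]
By Lemma \ref{first}(b) and (A3), the last term has norm at most $C\e^{2/5}$ in $L_1(I;L_2)$. By the same lemma and (A2), $\int_{t'}^{t''}\|\nabla u\|_\infty\le C\Lambda^{3/4}$. Therefore $DS'\,\nabla^\perp w(t)$ differs from $\nabla^\perp w(t')\circ S'$ in $L_2$ by at most $Ce^{C\Lambda^{3/4}}\e^{2/5}\le\eta$, and the same holds for $S''$. The flow preserves area and $\nabla w^\flat$ is bounded. So the bracket in \eqref{gain} is at most $C(\eta+\gamma(t)+d)$. Since also $|\Gamma_d*\nabla w^\flat|\le Cd$, we conclude that
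\begin{equation}\label{key}
|\Gamma_d*\nabla w^\sharp(t,x_0)|\le C(\eta+\gamma(t))\bigl(q^{\sigma/2}+e^{-\sqrt\Lambda/2}\bigr)+Cd .
\end{equation}

\emph{Step 4: summation.} For the terms in \eqref{sum} we have $q\le d+4s/d$. Only a bounded number of them have $d+4s/d>q_0$, and for these we use \eqref{triv}. For the others we use both \eqref{triv} and \eqref{key}. There are at most $C\Lambda$ terms, and
\[
\sum_{s\le d\le1}(d+4s/d)^{\sigma/2}\le C,\qquad\sum_{d\le1}\min(\gamma,d)\le C\sqrt\gamma .
\]
Thus the bracket in \eqref{sum} is at most $C(\eta+\gamma+\sqrt\gamma)$. Choosing $C_1$ larger than this constant closes the induction.
\end{proof}

By Lemma \ref{strain}, the equation $\dot y=\nabla u(t,z(t))y$ has, for $|t|\le T/2$, two solutions $g(t)\be^+(t)$ and $g(t)^{-1}\be^-(t)$ such that $g(0)=1$ and
\begin{equation}\label{frame}
|\be^\pm(t)-\bn^\pm|\le C\sqrt\eta,\qquad\Bigl|\log\frac{g(t)}{g(s)}-(t-s)\Bigr|\le C\sqrt\eta\,(1+|t-s|).
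\end{equation}
To see this, take the solution which is parallel to $\bn^+$ at $-T/2$, and let $g$ be its $\bn^+$ component. Its slope $r$ in the basis $\bn^+,\bn^-$ satisfies $\dot r=-2r+O(|\nabla u-B|)$ as long as $|r|\le1$. So $|r|\le C\sqrt\eta$ and $\dot g/g=1+O(|\nabla u-B|)$. The second solution is constructed in the same way, backwards from $T/2$. It has the stated form because the Wronskian is constant.

\subsection{The response to the force}
Let $L\theta=-U\cdot\nabla(1-G)\theta$ be the Euler operator linearized at $\Omega$. The group $e^{tL}$ fixes $\cE$ pointwise and conserves $\langle\theta,(1-G)\theta\rangle$. So, for smooth $\theta$, the function $(e^{tL}\theta)^\sharp$ is bounded in $L_2$ and $(e^{tL}\theta)^\flat$ grows at most linearly. Duhamel's formula along the flow of $U$, used first in $L_4$ and then in $L_\infty$, gives
\begin{equation}\label{poly}
\|e^{tL}\theta\|_\infty\le C(1+t)^3\|\theta\|_\infty,\qquad t\ge0 .
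\end{equation}
Put $\partial=\partial_1-\partial_2$ and $f=\sin k\cdot x$, and define
\[
\hat\theta=\int_0^\infty e^{-t}e^{tL}f\,dt,\qquad n_k=\partial f(0)=|k_1|+|k_2|,\qquad m_k=\partial G\hat\theta(0).
\]
The number $n_k$ will measure the change of the vorticity along the stable curve, and $m_k$ the displacement of this curve. For $\sin x_1$ in place of $f$ both numbers equal one. Outside the first shell they always differ.

\begin{lemma}\label{mk}
For every $k$ as in \eqref{k} we have $|m_k|\le0.96\,n_k$.
\end{lemma}

\begin{proof}
The function $\hat\theta$ is odd. Write $\hat\theta=\sum'\hat\theta_j\sin j\cdot x$, with representatives that include $k$ and $(1,\pm1)$. The group $e^{tL}$ preserves the seminorm $\|\theta\|_*^2=\sum'(1-|j|^{-2})\theta_j^2$. So $\langle e^{tL}f,e^{sL}f\rangle_*$ is an even function of $t-s$, and integration gives $\|\hat\theta\|_*^2=\langle\hat\theta,f\rangle_*$. With $\lambda=\|f\|_*=(1-|k|^{-2})^{1/2}$, this means that
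\begin{equation}\label{cayley}
\|\hat\theta-f/2\|_*=\lambda/2,\qquad\|\hat\theta\|_*\le\lambda .
\end{equation}
Projecting the equation $\hat\theta+U\cdot\nabla(1-G)\hat\theta=f$ onto $\cE$, we find
\begin{equation}\label{shell}
\hat\theta^\flat=\tfrac14\hat\theta_{(1,1)}(\sin x_1+\sin x_2)-\tfrac14\hat\theta_{(1,-1)}(\sin x_1-\sin x_2).
\end{equation}
In particular $\|\nabla\hat\theta^\flat\|_\infty\le\lambda/2$. Integrating the same equation along the flow of $U$ gives
\begin{equation}\label{sup}
\|\hat\theta\|_\infty\le1+\sqrt2\,\|\nabla G\hat\theta\|_\infty .
\end{equation}

We cut off the high frequencies with $e^{s\Delta}$, where $s=1/200$. By Poisson summation, $\sum_{j\in\Z^2}e^{-r|j|^2}\le3.143/r$ for $0<r\le1$. Also $\sum_{|j|\ge2}|j|^{-2}e^{-|j|^2}\le0.03$. Hence
\[
\sum_{|j|\ge2}\frac{e^{-2s|j|^2}}{|j|^2}\le\int_{0.01}^1\Bigl(\frac{3.143}r-1-4e^{-r}-4e^{-2r}\Bigr)dr+0.03\le9.35,
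\]
and so
\begin{equation}\label{lattice}
\sum_{|j|\ge2}\frac{e^{-2s|j|^2}}{|j|^2-1}\le\tfrac43\cdot9.35\le12.5 .
\end{equation}
For a unit vector $\mathbf n$, the average of $(\mathbf n\cdot j)^2$ over the lattice points on a circle centered at $0$ is $|j|^2/2$. The Cauchy--Schwarz inequality, \eqref{cayley} and \eqref{lattice} therefore give
\[
\|\nabla Ge^{s\Delta}\hat\theta\|_\infty\le\lambda/2+\lambda\bigl(\tfrac14(4+12.5)\bigr)^{1/2}\le2.54\,\lambda .
\]
A directional derivative of the heat kernel at time $r$ has $L_1$ norm at most $(\pi r)^{-1/2}$. Thus
\[
\|\nabla G(1-e^{s\Delta})\hat\theta\|_\infty\le2\sqrt{s/\pi}\,\|\hat\theta\|_\infty\le0.08\,\|\hat\theta\|_\infty .
\]
Inserting the last two bounds in \eqref{sup}, we get $\|\hat\theta\|_\infty\le1.13+4.06\,\lambda$, and then
\begin{equation}\label{high}
|\partial G(1-e^{s\Delta})\hat\theta(0)|\le0.13+0.46\,\lambda .
\end{equation}

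By \eqref{shell}, we have $\partial Ge^{s\Delta}\hat\theta(0)=\sum'_{|j|>1}d_j\hat\theta_j$. Here $d_j=(j_1-j_2)|j|^{-2}e^{-s|j|^2}$, except that $d_{(1,-1)}=e^{-2s}-\frac12e^{-s}\in(0,\frac12)$. It follows that $|d_k|\le n_k/4$, and by \eqref{lattice}
\[
{\sum_{|j|>1}}'\frac{d_j^2}{1-|j|^{-2}}\le\tfrac12+\tfrac12\cdot12.5\le2.6^2 .
\]
Using \eqref{cayley} and \eqref{high}, we arrive at
\[
|m_k|\le n_k/8+1.3\,\lambda+0.13+0.46\,\lambda .
\]
If $n_k=2$, then $\lambda\le\sqrt3/2$ and the right side is less than $1.92$. If $n_k\ge3$, it is at most $n_k/8+1.89\le0.76\,n_k$.
\end{proof}

We now compare two solutions of the nonlinear equation.

\begin{lemma}\label{resp}
Let $h,h'\in\cN$, and put $\tilde h=h'-h$ and $v=u_{h'}-u_h$.

\textup{(a)} For $0\le t\le T$,
\[
\|v(t)\|_\infty\le Ce^{t/2000}|\tilde h|\le M|\tilde h|,\qquad\|v(t)\|_{C^{1/2}}\le CM^2|\tilde h| .
\]

\textup{(b)} Let $\partial_t\Theta=L\Theta+\dot\chi\tilde h$ and $\Theta(0)=0$. On any fixed interval $[0,t_*]$,
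\[
\|v(t)-K\Theta(t)\|_\infty\le\bigl(C\eta\,te^{t/2000}+o(1)\bigr)|\tilde h| .
\]
\end{lemma}

\begin{proof}
In this proof $w$ and $\gamma$ refer to $w_h$. The difference $\theta=w_{h'}-w_h$ vanishes at $t=0$ and solves
\begin{equation}\label{theta}
\partial_t\theta+u_{h'}\cdot\nabla\theta-\mu\Delta\theta=\dot\chi\tilde h-v\cdot\nabla w .
\end{equation}
Put $V=\|v\|_\infty$. For a small $\delta>0$ let $J=1-(1-\delta^2)G$ and $N^2=\langle\theta,J\theta\rangle$. Then $\delta\|\theta\|\le N$ and $\|(1-G)\theta\|\le N$. We have $v\cdot\nabla G\theta=0$ and $u_h\cdot\nabla G\theta=-v\cdot\nabla Gw$. These identities give
\[
N\dot N\le\langle J\theta,\dot\chi\tilde h\rangle-\langle\theta,v\cdot\nabla Jw\rangle .
\]
Here $Jw=\delta^2w^\flat+Jw^\sharp$, and $\langle\theta,v\cdot\nabla w^\flat\rangle=\langle(1-G)\theta,v\cdot\nabla w^\flat\rangle$. Therefore
\begin{equation}\label{N}
\dot N\le C\delta N+\delta^{-1}(\dot\chi|\tilde h|+\gamma V).
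\end{equation}

To estimate $V$, split $\theta=\theta_1+\theta_2$. Both parts vanish at $t=0$ and solve \eqref{theta}, with right sides $\dot\chi\tilde h-v\cdot\nabla w^\flat$ and $-v\cdot\nabla w^\sharp$ respectively. Then
\[
\|\theta_1\|_4\le|\tilde h|+C\int_0^t\|\theta\|,\qquad\|\theta_2\|\le\int_0^t\gamma V,\qquad\|\theta_2\|_4\le CM\int_0^tV .
\]
We have $\|K\theta_1\|_\infty\le C\|\theta_1\|_4$. Splitting the kernel of $K$ at radius $\e^2$ gives
\begin{equation}\label{theta2}
\|K\theta_2\|_\infty\le C\sqrt\Lambda\,\|\theta_2\|+C\e\|\theta_2\|_4\le C\int_0^tbV,\qquad b=\sqrt\Lambda\,\gamma+\e M .
\end{equation}
By (A2), $\int_0^tb\le2\eta t$. Combining these bounds with \eqref{N}, we get
\[
e^{-C\delta t}V(t)\le C_\delta\Bigl(|\tilde h|+\int_0^tb(s)e^{-C\delta s}V(s)\,ds\Bigr).
\]
So $V(t)\le C_\delta|\tilde h|\exp(C\delta t+2C_\delta\eta t)$. Choosing first $\delta$ and then $\eta$ proves the first bound in (a). The estimates above then give $\|\theta\|_4\le CM^2|\tilde h|$, which implies the second.

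For (b), the difference $r=\theta-\Theta$ solves
\[
\partial_tr+u_{h'}\cdot\nabla r+Kr\cdot\nabla\Omega-\mu\Delta r=\mu\Delta\Theta-v\cdot\nabla(w-\Omega)-(u_{h'}-U)\cdot\nabla\Theta .
\]
By part (a), (A1), (A2) and Lemma \ref{first}(a), the right side is $o(1)|\tilde h|$ in $L_1(0,t_*;L_2)$. Hence $\|r\|=o(1)|\tilde h|$. Also $\|\theta_2\|=o(1)|\tilde h|$ on $[0,t_*]$. So $(\theta_1-\Theta)/|\tilde h|$ is $o(1)$ in $L_2$ and bounded in $L_4$. It is then $o(1)$ in $L_3$, and $\|K(\theta_1-\Theta)\|_\infty=o(1)|\tilde h|$. It remains to add \eqref{theta2}.
\end{proof}

\subsection{The vorticity along the stable curve}
Put
\[
R=M^{-14},\qquad\varrho=\xi M^{-5}.
\]
Note that $\e=M^{-400}$, $\xi=M^{-199}$ and $\varrho=M^{-204}$. By \eqref{frame} there are times $-T/2\le t_-<0<t_+\le T/2$ with $g(t_-)=R^2$ and $g(t_+)=1/\varrho$. Superscripts $\pm$ will denote coordinates in the basis $\be^\pm(t)$. For $h\in\cN$ define the Melnikov integral
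\[
\cM(h)=\int_0^{t_+}g(t)^{-1}\,u_h^+(t,z(t))\,dt .
\]
The objects $z$, $g$ and $\be^\pm$ belong to the reference solution and do not depend on $h$.

Let $h,h'\in\cN$, and let $(\alpha,\beta)$ be the coordinates of $\tilde h=h'-h$. We claim that
\begin{equation}\label{mel}
\cM(h')-\cM(h)=-c_1(m_k\alpha+\beta)+O(\sqrt\eta\,|\tilde h|),\qquad c_1=(1-e^{-1})/\sqrt2 .
\end{equation}
Indeed, choose $t_*$ with $e^{-t_*/4}=\sqrt\eta$. For $t\ge t_*$ use \eqref{frame}, \eqref{poly} and Lemma \ref{resp}(a). For $t\le t_*$ use \eqref{frame}, Lemma \ref{resp}(b) and $z(t)=o(1)$. This shows that, up to the stated error, the left side of \eqref{mel} equals $\int_0^\infty e^{-t}\,\bn^+\cdot K\Theta(t,0)\,dt$. Now \eqref{mel} follows from $\bn^+\cdot K=-\partial G/\sqrt2$ and
\[
\int_0^\infty e^{-t}\Theta(t)\,dt=(1-e^{-1})(\alpha\hat\theta+\beta\sin x_1).
\]

\begin{lemma}\label{fibre}
If $h,h'\in\cN$ and $\cM(h)=\cM(h')$, then $|\alpha|\le C\xi M^{-3}$.
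\end{lemma}

\begin{proof}
\emph{Step 1: a family of trajectories.} In the coordinates $x=z(t)+y^+\be^++y^-\be^-$, the trajectories of $u_h$ solve
\[
\dot y^\pm=\pm(\dot g/g)\,y^\pm+F_h^\pm(t,y),\qquad F_h=u_h(t,x)-u(t,z)-\nabla u(t,z)(x-z).
\]
By Lemma \ref{resp}(a), \eqref{moduli} and interpolation between $C^0$ and $C^{3/2}$,
\begin{equation}\label{F}
|F_h(t,0)|\le C\xi M,\qquad|\nabla_yF_h|\le CM(|y|^{1/2}+\xi^{1/3}).
\end{equation}
For $|p|,|q|\le R$ we look for the solution with $y^-(t_-)=p$ and $y^+(t_+)=q$:
\begin{equation}\label{bvp}
y^-(t)=\frac{pR^2}{g(t)}+\int_{t_-}^t\frac{g(s)}{g(t)}F_h^-\,ds,\qquad
y^+(t)=q\varrho\,g(t)-\int_t^{t_+}\frac{g(t)}{g(s)}F_h^+\,ds .
\end{equation}
The kernel $\mathsf k(t,s)=g(s\wedge t)/g(s\vee t)$ is at most $Ce^{-|t-s|/2}$. It also satisfies $\mathsf k(t,s)\mathsf w(s)\le C\mathsf w(t)$ for each of the weights $\mathsf w=1,g,1/g$, and hence for their positive combinations. By \eqref{F}, on the ball $|y|\le CR$ the integral terms in \eqref{bvp} have Lipschitz constant at most $CTMR^{1/2}=o(1)$ in each of the corresponding weighted supremum norms. So \eqref{bvp} has a unique solution in this ball, it is $C^1$ in $(p,q)$, and
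\begin{gather}
|y(t)|\le C\bigl(R^3/g(t)+\varrho\,g(t)+\xi M\bigr),\label{ybound}\\
\partial_px^h_{p,q}=R^2g^{-1}(\be^-+o(1)),\qquad\partial_qx^h_{p,q}=\varrho\,g\,(\be^++o(1)),\label{jac}
\end{gather}
where $x^h_{p,q}(t)$ denotes the trajectory. At each time the map $(p,q)\mapsto x^h_{p,q}(t)$ is injective, since a trajectory is determined by one of its points. By \eqref{jac} its Jacobian is at least $R^2\varrho/2$ in absolute value.

\emph{Step 2: the two families start at almost the same points.} Let $y$ and $y'$ solve \eqref{bvp} for $h$ and $h'$ with the same $(p,q)$, and put $Y=y'-y$. By Lemma \ref{resp}(a), $|Y|\le C\xi M$. With $v=u_{h'}-u_h$,
\[
Y^+(0)=-\int_0^{t_+}g^{-1}\bigl(v^+(t,x^{h'}_{p,q})+F_h^+(t,y')-F_h^+(t,y)\bigr)dt .
\]
By assumption, $\int_0^{t_+}g^{-1}v^+(t,z)\,dt=0$. We subtract this integral and use Lemma \ref{resp}(a), \eqref{F} and \eqref{ybound}. This gives
\[
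|Y^+(0)|\le C\xi M^2\int_0^{t_+}g^{-1}\bigl(|y|^{1/2}+|y'|^{1/2}+\xi^{1/3}\bigr)dt\le C\xi M^2R^{3/2}.
\]
On $[t_-,0]$ we have $F_h=F_{h'}$ and $Y^-(t_-)=0$. The contraction estimate with weight $g$ on this interval gives $|Y(t)|\le Cg(t)|Y^+(0)|$. Hence
\begin{equation}\label{Yinit}
|Y(t_-)|\le C\xi M^2R^{7/2}.
\end{equation}

\emph{Step 3: transport of the vorticity.} Put $\bar w_h=w_h-Z$. Along $x(t)=x^h_{p,q}(t)$, equation \eqref{fast} gives
\begin{equation}\label{transport}
\int_0^1h(x(t))\,dt=\bar w_h(t_+,x(t_+))-\bar w_h(t_-,x(t_-))+\int_{t_-}^{t_+}\bigl(u_h\cdot\nabla Z-\mu\Delta w_h\bigr)(t,x(t))\,dt .
\end{equation}
We take the difference of this identity between $p$ and $-p$, and then the difference between $h'$ and $h$. We average the result over $(p,q)\in[R/2,R]\times[-R,R]$. The four terms on the right contribute as follows.
\begin{itemize}
\item At time $t_+$ we compare $p$ with $-p$. By \eqref{jac} the two points are within $CR^3\varrho$ of each other. By \eqref{moduli} the contribution is at most $CM^2R^3\varrho=CM^{-244}$.
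\item At time $t_-$ we have $\bar w_h=\bar w_{h'}$, and we compare $h'$ with $h$. By \eqref{Yinit} and \eqref{moduli} the contribution is at most $C\xi M^4R^{7/2}=CM^{-244}$.
\item In the term containing $Z$ we again compare $h'$ with $h$. Since $|v|+|Y|\le C\xi M$, the contribution is at most $CT\xi^2M^2\le M^{-395}$.
\item For the viscous term we use the Cauchy--Schwarz inequality, the bound on the Jacobian and $\|\Delta w_h\|\le M$. The contribution is at most $C\e TM(R^4\varrho)^{-1/2}\le M^{-268}$.
\end{itemize}
Only the last item requires the average. The right side of \eqref{transport} thus contributes at most $CM^{-244}=CR^3\xi M^{-3}$.

On the left side we may replace $x^{h'}$ by $x^h$, at a cost of at most $C\xi^2M$, because $\|\nabla h'\|_\infty\le C\xi$ by (A3). What remains is the average of
\[
\int_0^1\bigl(\tilde h(x^h_{p,q})-\tilde h(x^h_{-p,q})\bigr)dt .
\]
For $t\in[0,1]$ all these trajectories are within $o(1)$ of the origin. By \eqref{frame} and \eqref{jac}, the last integral equals
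\begin{equation}\label{signal}
2pR^2\Bigl(c_1(n_k\alpha+\beta)+O\bigl(\sqrt\eta\,(n_k|\alpha|+|\beta|)\bigr)\Bigr).
\end{equation}
By \eqref{mel} and the assumption, $|m_k\alpha+\beta|\le C\sqrt\eta\,|\tilde h|$. Lemma \ref{mk} then gives $|\beta|\le2n_k|\alpha|$ and
\[
|n_k\alpha+\beta|\ge(0.04-C\sqrt\eta\,)\,n_k|\alpha| .
\]
If $\eta$ is smaller than an absolute constant, the average of \eqref{signal} is therefore at least $R^3|\alpha|/C$ in absolute value. Comparing the two sides proves the lemma.
\end{proof}

\subsection{End of the proof}
By \eqref{mel}, the map $h=(\alpha,\beta)\mapsto(\alpha,\cM(h))$ is bi-Lipschitz on $\cN$, with constants depending only on $k$. Its image is compact, and on it $\cM$ ranges over a set of diameter at most $C_k\xi$. By Lemma \ref{fibre}, each section of the image on which $\cM$ is constant has diameter at most $C\xi M^{-3}$. By Fubini's theorem, the image has area at most $C_k\xi^2M^{-3}=C_k\e/M$. The same bound then holds for $\cN$, with a larger $C_k$. This proves Proposition \ref{thin}.\qed

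\begin{thebibliography}{99}
\bibitem{AS} T. Alazard and A. R. Said (2026). Generic small-scale creation in the two-dimensional Euler equation. arXiv:2603.13079.
\bibitem{Ar} V. I. Arnold (1966). On an a priori estimate in the theory of hydrodynamical stability. \emph{Izv. Vyssh. Uchebn. Zaved. Mat.}, no.~5, 3--5.
\bibitem{Ba} G. K. Batchelor (1969). Computation of the energy spectrum in homogeneous two-dimensional turbulence. \emph{Phys. Fluids} \textbf{12}, II-233--II-239.
\bibitem{BCPW} J. Bedrossian, M. Coti Zelati, S. Punshon-Smith and F. Weber (2020). Sufficient conditions for dual cascade flux laws in the stochastic 2d Navier--Stokes equations. \emph{Arch. Ration. Mech. Anal.} \textbf{237}, 103--145.
\bibitem{BK} A. Boritchev and S. Kuksin (2021). \emph{One-Dimensional Turbulence and the Stochastic Burgers Equation}. Amer. Math. Soc.
\bibitem{BG} H. Brezis and T. Gallouet (1980). Nonlinear Schr\"odinger evolution equations. \emph{Nonlinear Anal.} \textbf{4}, 677--681.
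\bibitem{De} S. A. Denisov (2009). Infinite superlinear growth of the gradient for the two-dimensional Euler equation. \emph{Discrete Contin. Dyn. Syst.} \textbf{23}, 755--764.
\bibitem{FGHR} F. Flandoli, M. Gubinelli, M. Hairer and M. Romito (2008). Rigorous remarks about scaling laws in turbulent fluids. \emph{Comm. Math. Phys.} \textbf{278}, 1--29.
\bibitem{GSV} N. Glatt-Holtz, V. \v Sver\'ak and V. Vicol (2015). On inviscid limits for the stochastic Navier--Stokes equations and related models. \emph{Arch. Ration. Mech. Anal.} \textbf{217}, 619--649.
\bibitem{HM} M. Hairer and J. C. Mattingly (2006). Ergodicity of the 2D Navier--Stokes equations with degenerate stochastic forcing. \emph{Ann. of Math.} \textbf{164}, 993--1032.
\bibitem{JYZ} I.-J. Jeong, Y. Yao and T. Zhou (2025). Superlinear gradient growth for 2D Euler equation without boundary. arXiv:2507.15739.
\bibitem{KiS} A. Kiselev and V. \v Sver\'ak (2014). Small scale creation for solutions of the incompressible two-dimensional Euler equation. \emph{Ann. of Math.} \textbf{180}, 1205--1220.
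\bibitem{Kr} R. H. Kraichnan (1967). Inertial ranges in two-dimensional turbulence. \emph{Phys. Fluids} \textbf{10}, 1417--1423.
\bibitem{Ku99} S. B. Kuksin (1999). Spectral properties of solutions for nonlinear PDEs in the turbulent regime. \emph{Geom. Funct. Anal.} \textbf{9}, 141--184.
\bibitem{Ku04} S. B. Kuksin (2004). The Eulerian limit for 2D statistical hydrodynamics. \emph{J. Stat. Phys.} \textbf{115}, 469--492.
\bibitem{KS} S. Kuksin and A. Shirikyan (2012). \emph{Mathematics of Two-Dimensional Turbulence}. Cambridge Univ. Press.
\bibitem{KS17} S. Kuksin and A. Shirikyan (2017). Rigorous results in space-periodic two-dimensional turbulence. arXiv:1712.09830.
\bibitem{Me} V. K. Melnikov (1963). On the stability of the center for time-periodic perturbations. \emph{Trans. Moscow Math. Soc.} \textbf{12}.
\bibitem{Sh} L. P. Shilnikov (1967). On a Poincar\'e--Birkhoff problem. \emph{Math. USSR Sb.} \textbf{3}, 353--371.
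\bibitem{SW} A.-S. Sznitman and K. Widmayer (2026). An inviscid limit to an effective energy-enstrophy diffusion process. arXiv:2602.15805.
\bibitem{WS} D. Wirosoetisno and T. G. Shepherd (1999). Nonlinear stability of Euler flows in two-dimensional periodic domains. \emph{Geophys. Astrophys. Fluid Dyn.} \textbf{90}, 229--246.
\bibitem{Yo} N. Yoshida (2012). Stochastic shear thickening fluids: Strong convergence of the Galerkin approximation and the energy equality. \emph{Ann. Appl. Probab.} \textbf{22}, 1215--1242.
\bibitem{Zl} A. Zlato\v s (2015). Exponential growth of the vorticity gradient for the Euler equation on the torus. \emph{Adv. Math.} \textbf{268}, 396--403.
\end{thebibliography}

\end{document}
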